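\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}

\def\botimes{\mathbin{\bar{\otimes}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sF}{\mathsf{F}}

\begin{document}
\title{Non-uniqueness of McDuff decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct continuum many non-McDuff II$_1$ factors, no two of them stably isomorphic, whose tensor products with the hyperfinite II$_1$ factor are all isomorphic. Thus fullness cannot be weakened to the absence of McDuff's property in Popa's cancellation theorem. The same phenomenon occurs in every type III$_\lambda$, and among continuous cores of type III$_1$ factors. The examples are amalgamated free products over a Cartan subalgebra.
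\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction}

Let $R$ be the hyperfinite II$_1$ factor and $N$ a factor with separable predual. Recall that $N$ is {\it full} if its asymptotic centralizer $N_\omega$ is trivial, and {\it McDuff} if $N\cong N\botimes R$. The latter happens exactly when $N_\omega$ is non-commutative (see \cite{McDuff} for type II$_1$). A {\it McDuff decomposition} of a factor $M$ is an isomorphism $M\cong N\botimes R$ in which $N$ is not McDuff. The basic question about this notion is whether $M$ determines $N$. Since $R$ absorbs amplifications, one can only hope to recover $N$ up to {\it stable isomorphism}, that is, to recover $N\botimes B(\ell^2)$.

For full factors the answer is affirmative. This is Popa's cancellation theorem \cite{Popa:IMRN}, which Houdayer, Marrakchi and Verraedt \cite{HMV} extended to all types. It applies, for instance, to the continuous core of a type III$_1$ free product factor whose $\tau$-invariant is the usual topology. Indeed, Tomatsu and Ueda \cite{TU} showed that this condition characterizes the fullness of the core, and Marrakchi \cite{Marrakchi} later did so for all full type III$_1$ factors. When fullness fails for an amalgamated free product, it often fails only mildly: the central sequences are confined to an abelian subalgebra, as in \cite[Lemma 8]{TU}, so that the factor is still not McDuff. One would like to know whether $R$ can be cancelled in such cases too. We show that, in general, it cannot.

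\begin{theorem}\label{T1}
There are II$_1$ factors $N_S$ with separable preduals, indexed by the sets $S$ of prime numbers, with the following properties{\rm:}
\begin{itemize}
\item[(1)] Every $(N_S)_\omega$ is commutative, so that no $N_S$ is McDuff.
\item[(2)] If $S\neq S'$, then $N_S$ and $N_{S'}$ are not stably isomorphic.
\item[(3)] All the $N_S\botimes R$ are isomorphic.
\end{itemize}
For each $0\leq\lambda\leq1$ there is also such a family consisting of type III$_\lambda$ factors.
\end{theorem}

Hence a single factor can have continuum many essentially different McDuff decompositions. The construction passes to continuous cores.

\begin{corollary}\label{C2}
There are continuum many type III$_1$ factors whose continuous cores are not McDuff, are mutually non-isomorphic, and become isomorphic after tensoring with $R$.
\end{corollary}

Uniqueness of the McDuff decomposition in the stronger sense of stable {\it unitary conjugacy} is known to characterize fullness \cite{HMV}. Uniqueness up to stable {\it isomorphism} does extend beyond the full case. Ioana and Spaas \cite{IS} proved it for $N=L^\infty(X)\rtimes\Gamma$, with a free ergodic probability measure preserving action, in two situations: when $\Gamma$ is a non-abelian free group, and when $\Gamma$ is not inner amenable and the orbit relation has a property introduced by Jones and Schmidt. To our knowledge, no factor with two McDuff decompositions that are not stably isomorphic has been found before.

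\medskip
All the $N_S$ come from one equivalence relation, twisted by different $2$-cocycles. A family of automorphisms $\theta_x$ of $R$ whose outer class is constant on equivalence classes gives a scalar $2$-cocycle, and this cocycle disappears after tensoring with $R$ (Lemma \ref{L3}). The real work is to find a family whose cocycle is not a coboundary (Proposition \ref{P6}). We build $\theta_x$ from two layers of unitaries on a chain of rapidly growing matrix algebras. A trivialization of the cocycle would give a symmetric field of rank one projections that is stable under noise, and a Fourier-analytic estimate excludes such a field.

Several ingredients are borrowed. Two-layer automorphisms are familiar from quantum cellular automata \cite{GNVW}. Our unitaries are modeled on the Khot--Vishnoi game \cite{KV} and its quantum strategy \cite{BRSW}. Lemma \ref{L5} is an elementary variant of the iterated non-commutative Khintchine inequality, cf.~\cite{HP}. Putting equivalence relations in free position by a generic conjugation goes back to \cite{Tornquist}. The deep results that we use are the computation of the $1$-cohomology of Bernoulli actions \cite{PS}, the Kurosh theorem for equivalence relations \cite{Alvarez}, and the uniqueness of Cartan subalgebras in amalgamated free products \cite{Ioana},\cite{BHR}.

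\medskip
Equivalence relations are always countable, Borel and non-singular on standard probability spaces, and null sets are ignored. Finite sets carry the uniform probability measure unless otherwise stated, and $\E$ denotes expectation. We write $\Vert\cdot\Vert_2$ and $\Vert\cdot\Vert_4$ for the (unnormalized) Schatten norms of matrices, and $\Vert\cdot\Vert_\tau$ for the $L^2$-norm given by the tracial state of $R$.

\section{Preliminary Facts}

Let $\cR$ be an equivalence relation on $X$. A {\it $2$-cocycle} is a $\mathbb{T}$-valued Borel function $c$ on triples of equivalent points such that
\[
c(x,y,z)c(x,z,t)=c(x,y,t)c(y,z,t),\qquad c(x,x,y)=c(x,y,y)=1 .
\]
The Feldman--Moore algebra $L(\cR,c)$ acts on $L^2(\cR)$. It is generated by the operators
\begin{equation}\label{eq:conv}
(a\xi)(x,z)=\sum_{y\sim x}c(x,y,z)\,a(x,y)\,\xi(y,z),
\end{equation}
where $a$ is a bounded Borel function supported on the graph of a partial isomorphism in $\cR$. The Cartan inclusion $L^\infty(X)\subseteq L(\cR,c)$ determines $\cR$ and the class of $c$ in $H^2(\cR,\mathbb{T})$ up to isomorphism \cite{FM}. The {\it order} of $c$ means the order of this class.

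A $2$-cocycle defines a central extension of the groupoid $\cR$ by $\mathbb{T}$, and it is a coboundary if and only if this extension has a multiplicative Borel section. If $r\colon E\to X$ is a Borel map with $r(x)\sim x$ for all $x\in E$, then $c\circ r$ and $c$ are cohomologous on $\cR|_E$, as one sees by conjugating with lifts of the arrows $(r(x),x)$. In particular, {\it if $\cR$ is ergodic, then restriction to a non-null set does not change the order of $c$}.

We call $c$ {\it absorbable} if there are Borel maps $\theta\colon X\to\Aut(R)$ and $u\colon\cR\to\mathcal{U}(R)$ such that
\begin{equation}\label{eq:abs}
\theta_x=\Ad u(x,y)\circ\theta_y,\qquad u(x,y)u(y,z)=c(x,y,z)\,u(x,z).
\end{equation}

\begin{lemma}\label{L3}
If $c$ is absorbable, then $L(\cR,c)\botimes R\cong L(\cR)\botimes R$.
\end{lemma}
\begin{proof}
Both algebras act on $L^2(\cR;L^2(R))$ and are generated by operators of the form \eqref{eq:conv} with $R$-valued $a$, the cocycle being $1$ for the second algebra. Define a unitary $W$ by $(W\xi)(x,z):=\theta_x(\xi(x,z))u(x,z)$. By \eqref{eq:abs},
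\begin{align*}
(Wa\xi)(x,z)&=\sum_y\theta_x(a(x,y))\,\theta_x(\xi(y,z))\,u(x,y)u(y,z)\\
&=\sum_y\theta_x(a(x,y))u(x,y)\,(W\xi)(y,z).
\end{align*}
So $\Ad W$ sends twisted convolution by $a$ to untwisted convolution by the kernel $\theta_x(a(x,y))u(x,y)$. This is a bijection between the two sets of generators.
\end{proof}

Recall that $\cE$ is the {\it free product} of subrelations $\cE_i$ if they generate $\cE$ and no reduced path is closed. Here a reduced path is a non-empty string of non-trivial arrows from the $\cE_i$ in which consecutive arrows have different indices $i$.

\begin{lemma}\label{L4}
Let $\cE$ be the free product of countably many $\cE_i$, let $p$ be a prime, and let $c$ be a $2$-cocycle on $\cE$ whose restriction to each $\cE_i$ has finite order prime to $p$. Then there is no subrelation of $\cE$ on which $c$ has order $p$.
\end{lemma}
\begin{proof}
Let $\cS$ be a subrelation on which $c^p$ is a coboundary. The Kurosh theorem of \cite{Alvarez} says that $\cS$ is the free product of a treeable relation and countably many relations $\cS_l$, each of which is carried into some $\cE_i$ by a partial isomorphism with graph in $\cE$. The order of $c$ on $\cS_l$ divides $p$ and is prime to $p$. Hence the central extension has a multiplicative section over $\cS_l$. It also has one over the treeable relation, obtained by lifting the oriented edges of a treeing. These sections extend along reduced paths to a multiplicative section over $\cS$. Thus $c$ is a coboundary on $\cS$.
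\end{proof}

The last preliminary fact concerns matrix-valued polynomials. Let $p$ be a prime, $\mu\subseteq\mathbb{T}$ the group of $p$th roots of unity, and $I$ a finite set. The characters of $\mu^I$ are the monomials $\chi_m$, $m\in(\mathbb{Z}/p)^I$. We call $|m|:=\sharp\supp m$ the {\it degree} of $\chi_m$, and write $m\perp m'$ if the supports are disjoint. Fix $D\geq1$ and let $\cP\subseteq L^2(\mu^I)$ be the span of the monomials of degree at most $D$. Let $\cH$ be a finite dimensional Hilbert space. For a function $Y=\sum_{|m|\leq D}\chi_mY_m$ from $\mu^I$ to $B(\cH)$ we set
\[
Y^\flat:=\sum_{a\perp b}|\chi_a\rangle\langle\chi_b|\otimes Y_{a-b}\in B(\cP\otimes\cH).
\]
A map of $\mu^I$ is called {\it affine} if it is a permutation of the coordinates followed by a translation.

\begin{lemma}\label{L5}
We have
\[
\Vert Y^\flat\Vert_2^2\leq2^D\,\E\Vert Y\Vert_2^2,\qquad \E\Vert Y\Vert_4^2\leq p^D\,\Vert Y^\flat\Vert_4^2 .
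\]
If $g$ is affine and $U$ is the unitary $f\mapsto f\circ g$ on $\cP$, then $(Y\circ g)^\flat=(U\otimes1)Y^\flat(U\otimes1)^*$.
\end{lemma}
\begin{proof}
Each $Y_m$ occurs $2^{|m|}$ times in $Y^\flat$, which gives the first inequality.

The coefficient of $\chi_r$ in $Y^*Y$ is $\sum_{m'-m=r}Y_m^*Y_{m'}$, and it vanishes unless $|r|\leq2D$. A pair with $m'-m=r$ can be written uniquely as $m=a-b$, $m'=a-b'$, where $a\perp r$, and $b,b'$ are supported in $\supp r$ with $b-b'=r$. For such $b,b'$ we have $\supp b\cup\supp b'=\supp r$, so $a\perp r$ holds exactly when $a\perp b$ and $a\perp b'$. Therefore the coefficient of $\chi_r$ is the sum of the block entries $((Y^\flat)^*Y^\flat)_{b,b'}$ over these pairs $(b,b')$. There are at most $p^{2D}$ of them, and different $r$ use different pairs. By the Parseval identity and the Cauchy--Schwarz inequality,
\[
\big(\E\Vert Y\Vert_4^2\big)^2\leq\E\Vert Y^*Y\Vert_2^2\leq p^{2D}\Vert(Y^\flat)^*Y^\flat\Vert_2^2=p^{2D}\Vert Y^\flat\Vert_4^4 .
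\]

Finally, $\chi_m\circ g=\gamma(m)\chi_{\pi m}$ for a character $\gamma$ of $(\mathbb{Z}/p)^I$ and a permutation $\pi$ of the coordinates. The last assertion follows, because $\pi$ preserves $\perp$ and $\gamma(a-b)=\gamma(a)\overline{\gamma(b)}$.
\end{proof}

\section{A Non-trivial Absorbable Cocycle}

This section is devoted to the next proposition. The prime $p$ is fixed throughout.

\begin{proposition}\label{P6}
There are an ergodic probability measure preserving equivalence relation $\cR$, containing the orbit relation of a free action of $\mathrm{SL}_3(\mathbb{Z})$, and an absorbable $\mu$-valued $2$-cocycle $c$ on $\cR$ that is not a coboundary.
\end{proposition}

\noindent
{\bf Heisenberg groups and cubes.}
Let $F=(\mathbb{Z}/p)^l$ and $\langle a,e\rangle:=\exp(2\pi\sqrt{-1}\,a\cdot e/p)$. On $\ell^2(F)$ define
\[
(\sZ_a\xi)(e):=\langle a,e\rangle\xi(e),\quad(\sX_b\xi)(e):=\xi(e-b),\quad(\sF\xi)(e):=|F|^{-1/2}\sum_{f}\langle e,f\rangle\xi(f),
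\]
so that $\sF\sX_b=\sZ_b\sF$. The Heisenberg group is $H(F):=\{\zeta\sZ_a\sX_b\mid\zeta\in\mu,\ a,b\in F\}$. Each non-trivial character of its center $\mu$ belongs to exactly one irreducible representation, and that representation has dimension $|F|$. We call a finite dimensional unitary representation of $H(F)$ {\it charged} if $\mu$ fixes no non-zero vector. If an operator $Y$ commutes with a charged representation, then every eigenvalue of $Y^*Y$ has multiplicity at least $|F|$, and hence
\begin{equation}\label{eq:mult}
\Vert Y\Vert_4^2\leq|F|^{-1/2}\Vert Y\Vert_2^2 .
\end{equation}

Let $C(F):=\mu^F\times\mu^F$, viewed as the group of pairs $s=(s',s'')$ of diagonal matrices with diagonal entries in $\mu$. For $g=\zeta\sZ_a\sX_b\in H(F)$ put
\[
s^g:=(s'\sZ_b,\ \sX_b^{-1}s''g),\qquad w(s):=s'\,\sF\,s'' .
\]
This is a right action of $H(F)$ on $C(F)$ by affine maps. The matrix $w(s)$ is unitary, and
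\begin{equation}\label{eq:w}
w(s^g)=w(s)g .
\end{equation}
Every entry of $w$ is a scalar multiple of a monomial of degree $2$.

\medskip\noindent
{\bf The chain.}
Set $D_j:=100\cdot4^j$ and $\varepsilon_j:=1/D_j$ for $j\geq1$, and set $\varepsilon_0:=1$. Let $F_0:=\{0\}$, and choose groups $F_j=(\mathbb{Z}/p)^{l_j}$, $j\geq1$, so large that
\begin{equation}\label{eq:growth}
\sum_{j\geq1}(2p)^{D_1+\dots+D_j}|F_j|^{-1/2}\leq\frac14 .
\end{equation}
For $j\geq0$ write
\[
V_j:=\ell^2(F_j),\quad H_j:=H(F_j),\quad G_j:=H(F_j\oplus F_{j+1}),\quad C_j:=C(F_j\oplus F_{j+1}).
\]
Then $G_j=\{k\otimes k'\mid k\in H_j,\ k'\in H_{j+1}\}$, and $w$ maps $C_j$ to the unitaries on $V_j\otimes V_{j+1}$.

Fix $1\leq i\leq n+1$ and a charged representation $\rho$ of $H_i$ on $\cH$. We call a function $Y\colon C_i\times\dots\times C_n\to B(\cH)$ {\it admissible} if it has degree at most $D_j$ in the variable $s_j\in C_j$ for each $j$, and
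\begin{equation}\label{eq:cov}
Y(s_i^{g_i},\dots,s_n^{g_n})=\rho(k_i)^*\,Y(s_i,\dots,s_n)\,\rho(k_i)
\end{equation}
whenever $g_j=\zeta_j\,k_j\otimes k_{j+1}$ with $\zeta_j\in\mu$ and $(k_i,\dots,k_{n+1})\in H_i\times\dots\times H_{n+1}$. For $i=n+1$ this just means an operator commuting with $\rho$. The point of the next lemma is that its bound does not depend on $n$.

\begin{lemma}\label{L7}
Every admissible function $Y$ on $C_1\times\dots\times C_n$ satisfies $\E\Vert Y\Vert_4^2\leq\frac14\E\Vert Y\Vert_2^2$.
\end{lemma}
\begin{proof}
Put $\kappa_{n+1}:=|F_{n+1}|^{-1/2}$ and $\kappa_i:=(2p)^{D_i}(|F_i|^{-1/2}+\kappa_{i+1})$. Then $\kappa_1\leq1/4$ by \eqref{eq:growth}. We show by descending induction on $i$ that $\E\Vert Y\Vert_4^2\leq\kappa_i\,\E\Vert Y\Vert_2^2$ for all admissible $Y$ on $C_i\times\dots\times C_n$. The case $i=n+1$ is \eqref{eq:mult}.

Let $i\leq n$. Apply the operation $\flat$ in the variable $s_i$, with $D=D_i$. The result $Y^\flat$ is a $B(\cP\otimes\cH)$-valued function of $(s_{i+1},\dots,s_n)$. It obeys the same degree bounds, since $\flat$ is linear. Let $U$ be the representation $(U_gf)(s):=f(s^g)$ of $G_i$ on $\cP$. Write $\cP=\cP_0\oplus\cP_1$, where $\cP_0$ is the space of vectors fixed by $\mu$. We now combine the last assertion of Lemma \ref{L5} with \eqref{eq:cov}.

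The invariance under $\zeta_i$ shows that the values of $Y^\flat$ commute with $U_\zeta\otimes1$ for $\zeta\in\mu$. Hence $Y^\flat=Y^\flat_0\oplus Y^\flat_1$ on $(\cP_0\otimes\cH)\oplus(\cP_1\otimes\cH)$.

The covariance under $k_i$ shows that the values of $Y^\flat$ commute with the representation $k\mapsto U_{k\otimes1}\otimes\rho(k)$ of $H_i$. This representation is charged on $\cP_0\otimes\cH$. So \eqref{eq:mult} gives $\Vert Y^\flat_0\Vert_4^2\leq|F_i|^{-1/2}\Vert Y^\flat\Vert_2^2$ at every point.

The remaining invariances say that $Y^\flat_1$ satisfies \eqref{eq:cov} for the representation $k\mapsto U_{1\otimes k}\otimes1$ of $H_{i+1}$, which is charged on $\cP_1\otimes\cH$. So $Y^\flat_1$ is admissible, and the induction hypothesis applies to it.

By the two inequalities of Lemma \ref{L5} we conclude that
\begin{align*}
\E\Vert Y\Vert_4^2&\leq p^{D_i}\,\E\big(\Vert Y^\flat_0\Vert_4^2+\Vert Y^\flat_1\Vert_4^2\big)\\
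&\leq p^{D_i}\big(|F_i|^{-1/2}+\kappa_{i+1}\big)\,\E\Vert Y^\flat\Vert_2^2\leq\kappa_i\,\E\Vert Y\Vert_2^2 .\qedhere
\end{align*}
\end{proof}

\noindent
{\bf The automorphisms.}
Let $X_j:=C_j\times G_j$ with the free right $G_j$-action $(s,h)g:=(s^g,hg)$, and let $X:=\prod_{j\geq0}X_j$. For $x=(s_j,h_j)_j\in X$ we write $w_j(x):=w(s_j)$. The compact group $K:=\prod_{j\geq1}H_j$ acts freely on $X$ by
\[
(xk)_j:=x_j\,(k_j\otimes k_{j+1}),\qquad\text{where }k_0:=1 .
\]
Realize $R$ as the tracial infinite tensor product of the $B(V_j)$, $j\geq1$. The unitaries $w_j(x)$ with $j$ even act on disjoint sets of tensor factors, which together cover all of them. The same is true for $j$ odd. So we may define
\[
\alpha^0_x:=\bigotimes_{j\text{ even}}\Ad w_j(x),\qquad\alpha^1_x:=\bigotimes_{j\text{ odd}}\Ad w_j(x),\qquad\theta_x:=\alpha^0_x\circ(\alpha^1_x)^{-1}.
\]
By \eqref{eq:w} we have $\alpha^i_{xk}=\alpha^i_x\circ\bigotimes_j\Ad k_j$ for $i=0,1$. Hence $\theta_{xk}=\theta_x$.

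Write $x\approx y$ if $\sum_j\Vert w_j(x)-w_j(y)\Vert_\tau<\infty$. In this case the products
\[
v^0(x,y):=\prod_{j\text{ even}}w_j(x)w_j(y)^*,\qquad v^1(x,y):=\prod_{j\text{ odd}}w_j(x)w_j(y)^*
\]
converge to unitaries in $R$. They satisfy $\alpha^i_x=\Ad v^i(x,y)\circ\alpha^i_y$ and $v^i(x,y)v^i(y,z)=v^i(x,z)$. It follows that $v(x,y):=v^0(x,y)\,\theta_y(v^1(x,y))^*$ satisfies
\begin{equation}\label{eq:v}
\theta_x=\Ad v(x,y)\circ\theta_y,\quad v(x,y)v(y,z)=v(x,z),\quad v(xk,yk)=v(x,y).
\end{equation}

The non-trivial elements of all the $G_j$ are uniformly bounded away from $1$ in $\Vert\cdot\Vert_\tau$. Hence $xk\approx x$ if and only if $k$ belongs to
\[
K_0:=\{k\in K\mid k_j\otimes k_{j+1}=1\text{ for all large }j\}.
\]
For $k\in K_0$, the $k_j$ are eventually scalars, and $k_{2m+1}$ is eventually a constant $\sigma(k)\in\mu$. For large $m$ we have $v^0(xk,x)=\alpha^0_x(k_1\otimes\dots\otimes k_{2m+1})$ and $v^1(xk,x)=\alpha^1_x(k_1\otimes\dots\otimes k_{2m})$. Therefore
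\begin{equation}\label{eq:sigma}
v(xk,x)=\sigma(k)1,\qquad k\in K_0 .
\end{equation}
Two kinds of elements of $K_0$ will be used. The first are the elements of a single $H_j$, on which $\sigma=1$. The second are the elements $(1,\dots,1,\zeta,\zeta^{-1},\zeta,\zeta^{-1},\dots)$ with $\zeta\in\mu$, the first $\zeta$ being in position $j+1$. Such an element acts by $\zeta\in G_j$ on $X_j$, fixes all other coordinates, and has $\sigma=\zeta^{(-1)^j}$.

\medskip\noindent
{\bf The equivalence relation.}
Let $\Gamma_j$ be the finite group of permutations of $X_j$ that commute with $G_j$. It is transitive, because $G_j$ acts freely. Let $t\in C_j$ be random with independent coordinates, each chosen uniformly from $\mu$ with probability $\varepsilon_j$ and set equal to $1$ otherwise. Let $h'\in G_j$ be uniform and independent of $t$. We denote by $\nu_j$ the law of the random element
\[
(s,h)\longmapsto\big((s^{h^{-1}}t)^h,\ h'h\big)
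\]
of $\Gamma_j$. This element multiplies $s$ by a coordinate permutation of $t$, and it resamples $h$. Hence its Markov operator $P_j$ on $L^2(X_j)$ is self-adjoint: it multiplies $\chi_m(s)$ by $(1-\varepsilon_j)^{|m|}$, and it vanishes on the orthogonal complement of the functions of $s$. In particular, $P_0$ is the projection onto the constants.

Put $\Lambda:=\mathrm{SL}_3(\mathbb{Z})$, with unit $e$, and $\Omega:=\big(\prod_{j\geq0}(\Gamma_j,\nu_j)\big)^\Lambda$. Let $\Gamma$ be the countable group of measure preserving transformations of $X\times\Omega$ generated by
\begin{itemize}
\item the group $\bigoplus_j\Gamma_j$, acting on $X$;
\item the Bernoulli action of $\Lambda$ on $\Omega$;
\item the transformation $T(x,\omega):=(\omega(e)x,\omega)$.
\end{itemize}
The first two already generate an ergodic group. Let $K$ act trivially on $\Omega$. Then $\Gamma$ commutes with $K$, and we define $\cR$ to be the orbit relation of $\Gamma$ on $(X/K)\times\Omega$. It is ergodic, and $\Lambda$ acts freely. We write $\widetilde{\cR}$ for the orbit relation of $\Gamma$ on $X\times\Omega$.

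Since $P_jw_j=(1-\varepsilon_j)^2w_j$, we have $\E\Vert w_j(\omega(e)x)-w_j(x)\Vert_\tau^2\leq4\varepsilon_j$. As $\sum_j\varepsilon_j^{1/2}<\infty$, the $X$-coordinates of $\widetilde{\cR}$-equivalent points satisfy $x\approx y$ almost everywhere.

Lift each arrow of $\cR$, in a Borel way, to an arrow $((x,\omega),(y,\omega'))$ of $\widetilde{\cR}$, lifting units to units. Let $u$ take the value $v(x,y)$ on it. By \eqref{eq:v} and \eqref{eq:sigma}, a different lift changes this value only by a factor in $\mu$. Hence \eqref{eq:abs} holds for $\theta$ and $u$ with a $\mu$-valued $2$-cocycle $c$ on $\cR$.

\medskip\noindent
{\bf Proof of Proposition \ref{P6}:}
It remains to show that $c$ is not a coboundary. Suppose that it is. Then we can multiply $u$ by a $\mathbb{T}$-valued function to get a multiplicative map $u'\colon\cR\to\mathcal{U}(R)$. Pull $u'$ back to $\widetilde{\cR}$ and write $v=\beta u'$. Then $\beta\colon\widetilde{\cR}\to\mathbb{T}$ is a $1$-cocycle, and
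\begin{equation}\label{eq:beta}
\beta(zk,z'k)=\beta(z,z')\quad(k\in K),\qquad\beta(zk,z)=\sigma(k)\quad(k\in K_0).
\end{equation}

\medskip\noindent
{\it Step 1: Normalization of $\beta$.}
By \cite{PS}, every $\mathbb{T}$-valued $1$-cocycle for a Bernoulli action of a property (T) group is cohomologous to a character. The group $\Lambda$ has property (T) and is perfect, so all such cocycles for $\Lambda\curvearrowright\Omega$ are coboundaries. The transfer function is unique up to a scalar, and so it can be chosen to depend measurably on the cocycle.

By \eqref{eq:beta}, the restriction of $\beta$ to $\Lambda$ is a measurable family of such cocycles indexed by $X/K$. Dividing $\beta$ by the coboundary of a $K$-invariant function, we may thus assume that $\beta=1$ on the $\Lambda$-orbits. This does not affect \eqref{eq:beta}. Now $\bigoplus_j\Gamma_j$ commutes with $\Lambda$, which is ergodic on $\Omega$. Hence {\it $\beta((x,\omega),(y,\omega))$ does not depend on $\omega$ when $x$ and $y$ differ in finitely many coordinates}.

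\medskip\noindent
{\it Step 2: A noise-stable line at the end of a finite chain.}
The function $\psi(z):=\beta(Tz,z)$ is $K$-invariant. For a given $n$, write $x=(a,y)$ with $a\in X_{\leq n}:=X_0\times\dots\times X_n$ and $y\in\prod_{j>n}X_j$. Choose an odd $n$ so large that $\psi$ is within $L^2$-distance $1/16$ of a function of $(a,\omega)$ alone. The group $H_{n+1}$ acts on $a$ through $X_n$ and on $y$ through $X_{n+1}$, and $\psi(ak,y,\omega)=\psi(a,yk^{-1},\omega)$. Consequently,
\begin{equation}\label{eq:psi}
\E\,|\psi(ak,y,\omega)-\psi(a,y,\omega)|^2\leq(1/8)^2,\qquad k\in H_{n+1}.
\end{equation}

Fix $o\in X_{\leq n}$ and set $f_y(a):=\beta((a,y,\omega),(o,y,\omega))$. By Step 1 this does not depend on $\omega$. Write $\omega(e)(a,y)=(a^+,y^+)$. The cocycle identity gives
\[
\psi(a,y,\omega)=f_{y^+}(a^+)\;\beta\big((o,y^+,\omega),(o,y,\omega)\big)\;\overline{f_y(a)} .
\]
The middle factor does not depend on $a$, and $(ak)^+=a^+k$. Define unit vectors $\Phi_y(a)\in L^2(H_{n+1})$ by
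\[
\Phi_y(a)(k):=f_y(ak)\,\overline{f_y(a)} .
\]
Averaging \eqref{eq:psi} over $k$ then gives $\E\Vert\Phi_{y^+}(a^+)-\Phi_y(a)\Vert^2\leq(1/8)^2$.

By \eqref{eq:beta}, for almost every $y$ we have $f_y(ak)=\sigma(k)f_y(a)$ for all $k\in K_0$ that act trivially on $\prod_{j>n}X_j$. The pair $(y,y^+)$ is independent of $(a,a^+)$. So we can fix $y$ and $y^+$, both with this property, such that $\Phi:=\Phi_y$ and $\Phi':=\Phi_{y^+}$ satisfy
\begin{equation}\label{eq:Phi}
\E\Vert\Phi'(a^+)-\Phi(a)\Vert^2\leq(1/8)^2 .
\end{equation}
Here $a$ is uniform, and $a\mapsto a^+$ is one step of the Markov operator $P:=P_0\otimes\dots\otimes P_n$.

We record the symmetries of $\Phi$. It is invariant under $H_1,\dots,H_n$ and under the center $\mu$ of each $G_j$, $j\leq n$. Indeed, these act on $a$ through $K_0$ and commute with $H_{n+1}$. Let $\pi$ be the left regular representation of $H_{n+1}$. For $k\in H_{n+1}$, the vector $\Phi(ak)$ is a scalar multiple of $\pi(k)^*\Phi(a)$. Since $n$ is odd, $\Phi(a)(\zeta k)=\zeta^{-1}\Phi(a)(k)$ for $\zeta\in\mu$, and likewise for $\Phi'$. So $\Phi$ and $\Phi'$ take values in the subspace $\cK$ on which $\pi(\zeta)=\zeta$. As a representation of $H_{n+1}$, $\cK$ is a multiple of $V_{n+1}$.

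\medskip\noindent
{\it Step 3: Transport to the beginning of the chain.}
For $1\leq j\leq n$ define an isometry
\[
J_j(a)\colon V_{j+1}\to(V_j\otimes V_{j+1})\otimes\overline{V_j},\qquad
J_j(a)\xi:=|F_j|^{-1/2}\sum_{b\in F_j}w_j(a)(\delta_b\otimes\xi)\otimes\overline{\delta_b}.
\]
If $w_j(a)$ is replaced by $w_j(a)(k\otimes k')$, then $J_j(a)$ is replaced by $(1\otimes\bar k)^*J_j(a)k'$. So we regard the factor $V_j\otimes V_{j+1}$ of the range as a multiplicity space, on which no group acts. Starting from $\cK$, apply
\[
J_n(a),\ \overline{J_{n-1}(a)},\ J_{n-2}(a),\ \dots,\ J_1(a)
\]
in this order, each tensored with the identity on the multiplicity space accumulated so far. We obtain an isometry $J(a)\colon\cK\to\cH$, where $\cH$ carries a multiple $\rho$ of the charged representation $\overline{V_1}$ of $H_1$. The intermediate group elements cancel, so that
\[
J(ak)=\rho(k_1)^*J(a)\pi(k_{n+1}),\qquad k\in H_1\times\dots\times H_{n+1}.
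\]
The center of each $G_j$ multiplies $J(a)$ by scalars.

Each of $w_1,\dots,w_n$ enters $J$ exactly once. Hence $PJ=\eta J$ with $\eta:=\prod_{j=1}^n(1-\varepsilon_j)^2$, and
\[
\E\Vert(J(a^+)-J(a))\Phi(a)\Vert^2=2-2\eta\leq4\sum_{j\geq1}\varepsilon_j\leq(1/8)^2 .
\]
Together with \eqref{eq:Phi}, this shows that the unit vectors $\Psi:=J\Phi$ and $\Psi':=J\Phi'$ satisfy $\E\Vert\Psi'(a^+)-\Psi(a)\Vert^2\leq1/16$.

Let $Q(a)$ and $Q'(a)$ be the rank one projections onto $\Psi(a)$ and $\Psi'(a)$. Then $Q$ and $Q'$ are unit vectors in the Hilbert space of $B(\cH)$-valued functions on $X_{\leq n}$, with norm $\Vert Q\Vert^2:=\E\Vert Q(a)\Vert_2^2$. Since $P$ is self-adjoint,
\begin{equation}\label{eq:PQ}
\Vert PQ\Vert\geq\langle PQ',Q\rangle=\E\,|\langle\Psi'(a^+),\Psi(a)\rangle|^2\geq15/16 .
\end{equation}
Moreover, $Q(ak)=\rho(k_1)^*Q(a)\rho(k_1)$ for $k\in H_1\times\dots\times H_{n+1}$, and $Q$ is invariant under the center of each $G_j$.

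\medskip\noindent
{\it Step 4: The contradiction.}
Consider the subspace of functions that depend only on $(s_1,\dots,s_n)$ and have degree at most $D_j$ in each $s_j$. Let $Y$ be the orthogonal projection of $Q$ onto it. The subspace is invariant under all the $G_j$, so $Y$ inherits the symmetries of $Q$ and is admissible. Lemma \ref{L7} gives $(\E\Vert Y\Vert_4^2)^{1/2}\leq1/2$.

The subspace also reduces $P$. On its orthogonal complement $P$ has norm at most $1/2$, because $(1-\varepsilon_j)^{D_j}\leq1/2$. By \eqref{eq:PQ},
\[
(15/16)^2\leq\Vert Y\Vert^2+\tfrac14\Vert Q-Y\Vert^2=1-\tfrac34\Vert Q-Y\Vert^2,
\]
and so $\Vert Q-Y\Vert<1/2$. But $\Vert Q(a)\Vert_4=1$ for every $a$, and $\Vert\cdot\Vert_4\leq\Vert\cdot\Vert_2$. Hence
\[
1=(\E\Vert Q\Vert_4^2)^{1/2}\leq(\E\Vert Y\Vert_4^2)^{1/2}+\Vert Q-Y\Vert<1,
\]
which is absurd. \qed

\section{Proof of Theorem \ref{T1}}

For each prime $p$, let $\cR_p$ and $c_p$ be given by Proposition \ref{P6}, on a probability space $Z_p$. Thus $c_p$ has order $p$. Let $\cR_0$ be one more ergodic equivalence relation, on a space $Z_0$. We take $Z_0$ to be a point in the II$_1$ case, and $\cR_0$ to be of type III$_\lambda$ in the type III$_\lambda$ case. Let $I$ consist of $0$ and the primes, and set $Z:=\prod_{i\in I}Z_i$.

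We first put the $\cR_i$ in free position. The connected group $\mathrm{SU}(2)$ contains free groups of every finite rank, so each non-trivial word equals $1$ only on a nowhere dense set. By Mycielski's theorem \cite{Mycielski}, $\mathrm{SU}(2)$ therefore contains a Cantor set of free generators. Choose two of them, $g$ and $g'$, and a Borel injection $(i,z)\mapsto g_{i,z}$ from $I\times Z$ into the remaining ones. We define the following relations on $Z\times\mathrm{SU}(2)$.
\begin{itemize}
\item For $i\in I$, two points $(z,y)$ and $(z',y')$ are $\cE_i$-equivalent if $(z_i,z'_i)\in\cR_i$, the other coordinates of $z$ and $z'$ agree, and $g_{i,z}^{-1}y=g_{i,z'}^{-1}y'$.
\item The relation $\cE_*$ is the orbit relation of $\langle g,g'\rangle$, acting on $\mathrm{SU}(2)$ by left translation.
\end{itemize}
After the measure preserving change of variable $y\mapsto g_{i,z}^{-1}y$, the relation $\cE_i$ is the product of $\cR_i$ with a trivial relation. Along a reduced path, $y$ is multiplied by a non-trivial reduced word in our free generators. Hence the relation $\cE$ generated by $\cE_*$ and the $\cE_i$ is their free product. We write $\cE'$ for the subrelation generated by the $\cE_i$, $i\in I$.

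Proper closed subgroups of $\mathrm{SU}(2)$ are virtually abelian, so $\langle g,g'\rangle$ is dense. A function invariant under $\cE_*$ and all the $\cE_p$ therefore depends only on $z_0$. These relations preserve the measure. It follows that $\cE$ is ergodic and has the same associated flow as $\cR_0$.

For a set $S$ of primes, let $c_S$ be the product over $p\in S$ of the pullbacks of the $c_p$ to $\cE$. The product is finite at each triple, because an arrow of $\cE$ changes only finitely many coordinates of $z$. The restriction of $c_S$ to $\cE_p$ is $c_p$ if $p\in S$, and $c_S=1$ on all the other free factors. We define
\[
N_S:=L(\cE,c_S)\ \supseteq\ A:=L^\infty(Z\times\mathrm{SU}(2)).
\]
This is a factor of the required type. Since $\cE$ is the free product of $\cE'$ and $\cE_*$,
\begin{equation}\label{eq:afp}
N_S=L(\cE',c_S)\star_AL(\cE_*)
\end{equation}
with respect to the canonical conditional expectations $E_A$. Note that $\cE'$ and $\cE_*$ contain the orbit relations of free measure preserving actions of $\mathrm{SL}_3(\mathbb{Z})$ and $\langle g,g'\rangle$, respectively.

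\medskip\noindent
{\bf Proof of Theorem \ref{T1} (1):}
This is the usual paradoxical decomposition argument; compare \cite{Ueda}. Let $\varphi$ be the state given by $E_A$ and the probability measure, and let $(x_n)$ represent an element of $(N_S)_\omega$. View each $x_n$ as a function in $L^2(\cE)=L^2(N_S,\varphi)$, and put $m(B):=\lim_{n\to\omega}\Vert1_Bx_n\Vert^2$ for Borel sets $B\subseteq\cE$. Then $m$ is finitely additive. It is invariant under $\gamma\times\gamma$ for every measure preserving $\gamma$ in the full group of $\cE$.

Let $B'$ and $B_*$ be the sets of off-diagonal pairs whose reduced path, with respect to the two free factors $\cE'$ and $\cE_*$, begins in $\cE'$ and in $\cE_*$, respectively. A non-trivial element of $\mathrm{SL}_3(\mathbb{Z})$ moves $B_*$ into $B'$. The elements $g$ and $g'$ move $B'$ onto disjoint subsets of $B_*$. Thus $2m(B')\leq m(B_*)\leq m(B')$, and both numbers vanish. This means that $\Vert x_n-E_A(x_n)\Vert_\varphi\to0$ as $n\to\omega$. Hence $(N_S)_\omega\subseteq A^\omega$. \qed

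\medskip\noindent
{\bf Proof of Theorem \ref{T1} (2):}
We first recover $S$ from the cocycle.

\medskip\noindent
{\bf Claim:} Let $E\subseteq Z\times\mathrm{SU}(2)$ be non-null. A prime $p$ belongs to $S$ if and only if $c_S$ has order $p$ on some subrelation of $\cE|_E$.

\medskip\noindent
(Proof of Claim) If $p\notin S$, there is no such subrelation by Lemma \ref{L4}. If $p\in S$, then $c_S^p=1$ on $\cE_p|_E$. Were $c_S$ a coboundary there, Fubini's theorem would make $c_p$ a coboundary on the restriction of $\cR_p$ to a non-null set. This is impossible, since $\cR_p$ is ergodic and $c_p$ has order $p$. The claim follows.

\medskip
Next we use the following theorem: if $A$ is abelian and neither $M_1$ nor $M_2$ has an amenable direct summand, then every Cartan subalgebra of the factor $M_1\star_AM_2$ embeds into $A$ in the sense of Popa's intertwining. This is \cite[Theorem 1.3]{Ioana} in the tracial case and \cite[Theorem B]{BHR} in general. It applies to \eqref{eq:afp}, thanks to the free actions of non-amenable groups noted above. Moreover, if one Cartan subalgebra of a factor embeds into another in this sense, then the two are unitarily conjugate; see \cite[Theorem A.1]{Popa:Betti} and \cite[Theorem 2.5]{HV}. So $A$ is the only Cartan subalgebra of $N_S$ up to unitary conjugacy.

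Suppose now that $N_S$ and $N_{S'}$ are stably isomorphic. After exchanging $S$ and $S'$ if necessary, $N_S\cong1_EN_{S'}1_E=L(\cE|_E,c_{S'})$ for some non-null set $E$. The isomorphism can be chosen to match the Cartan subalgebras. By \cite{FM} it gives an isomorphism $\cE\cong\cE|_E$ that matches the classes of $c_S$ and $c_{S'}$. The claim now yields $S=S'$. \qed

\medskip\noindent
{\bf Proof of Theorem \ref{T1} (3):}
Let $S\neq\emptyset$, and let $\theta^p$ and $u_p$ satisfy \eqref{eq:abs} for $c_p$. Identify $R$ with the tracial tensor product of copies of $R$ indexed by $S$. Then $\bigotimes_{p\in S}\theta^p_{z_p}$ and $\bigotimes_{p\in S}u_p(z_p,z'_p)$ satisfy \eqref{eq:abs} for $c_S$. In the second tensor product all but finitely many terms equal $1$. Lemma \ref{L3} gives $N_S\botimes R\cong L(\cE)\botimes R=N_\emptyset\botimes R$. \qed

\medskip\noindent
{\bf Proof of Corollary \ref{C2}:}
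Take $\cR_0$ of type III$_1$. The continuous core $\widetilde{N_S}$ is the algebra of the Maharam extension of $\cE$ to $Z\times\mathrm{SU}(2)\times\mathbb{R}$, twisted by the pullback of $c_S$. Equip $\mathbb{R}$ with a probability measure equivalent to Lebesgue measure. The Maharam extension is ergodic, and it is the free product of the lifts of $\cE_*$ and the $\cE_i$. The lifts of $\cE_*$ and the $\cE_p$ do not move the new coordinate. Nothing else was used in the proofs of (1) and (2), so these assertions hold for the $\widetilde{N_S}$. Finally, $\widetilde{N_S}\botimes R$ is the continuous core of $N_S\botimes R$, which does not depend on $S$ by (3). \qed

\medskip
We end with a by-product of the proof.

\begin{remark}\label{R8}
If $S\neq\emptyset$, the unique Cartan subalgebra of $N_S$ has a non-trivial $2$-cocycle. So $N_S$ is not the untwisted algebra of any equivalence relation. On the other hand, $N_S\botimes R$ is the untwisted algebra of the product of $\cE$ with the hyperfinite II$_1$ relation. Thus the property of being an untwisted equivalence relation factor does not descend from $N\botimes R$ to $N$.
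\end{remark}

Our examples are free products with amalgamation over a Cartan subalgebra. We do not know whether $R$ can be cancelled when $N$ is a non-full continuous core of one of the plain free product factors considered in \cite{TU}.

\end{document}
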